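\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega^{\mathrm{spin}}}
\newcommand{\Kt}{\mathrm{K3}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\setlist[enumerate]{label=(\roman*),leftmargin=1cm}

\title[Singular metrics of positive scalar curvature]{On singular metrics of positive scalar curvature and Schoen's conjecture in dimensions five, six and seven}
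\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Schoen predicts that the obstructions to positive scalar curvature persist for $L^\infty$-metrics which are singular along a submanifold of codimension at least three. Counterexamples were known from dimension eight on. We disprove the conjecture in every dimension $n\geq5$. Our main result states that a product $S\times F$ of dimension at least five, where $S$ is any closed manifold and $F$ is a closed, simply connected spin manifold of dimension at least three, carries an $L^\infty$-metric of positive scalar curvature which is singular only along $S\times\{\mathrm{pt}\}$. The proof applies the Gromov--Lawson construction to compact families of local problems, at all scales simultaneously.

As an application, we obtain such metrics on every closed spin manifold of dimension at least five with free fundamental group.
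\end{abstract}

\maketitle

\section{Introduction}

The purpose of this work is to show that a singularity of codimension four can remove an index obstruction to positive scalar curvature, and that this happens in every dimension from five on.

An \emph{$L^\infty$-metric} on a closed manifold $M$ is a measurable metric $g$ such that $\Lambda^{-1}g_0\le g\le\Lambda g_0$ almost everywhere, for some smooth metric $g_0$ and some $\Lambda\geq1$. If $g$ is smooth with $\scal_g>0$ on the complement of a closed submanifold $S$, we say that it has \emph{positive scalar curvature away from $S$}. Along hypersurfaces and along submanifolds of codimension two such a metric can conceal negative curvature. The following statement, recorded by C.~Li and C.~Mantoulidis \cite[Conjecture 1.5]{LiM}, asserts that this is impossible in higher codimension.

\begin{conj}[Schoen]
Let $M^n$ be a closed manifold which admits no smooth metric of positive scalar curvature. Let $g$ be an $L^\infty$-metric which is smooth and has $\scal_g\geq0$ outside a closed submanifold of codimension at least $3$. Then $g$ extends to a smooth Ricci-flat metric on $M$.
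\end{conj}

Li and Mantoulidis proved this for $n=3$. D.~Kazaras \cite{Kaz} treated isolated singularities on enlargeable $4$-manifolds, and the case of tori is studied by J.~Wang, J.~Wang and Z.~Xie \cite{WWX}. On the other hand, S.~Cecchini, G.~Frenck and R.~Zeidler \cite{CFZ} found counterexamples in every dimension $n\geq8$. To our knowledge none was known in lower dimensions.

\begin{mthm}\label{thm:A}
For every $n\geq5$ the manifold $T^{n-4}\times\Kt$ carries an $L^\infty$-metric of positive scalar curvature away from $T^{n-4}\times\{\mathrm{pt}\}$. Hence Schoen's conjecture is false in every dimension $n\geq5$.
\end{mthm}

The examples of \cite{CFZ} are modelled on cones over exotic metrics of positive scalar curvature on spheres, and their singular sets have codimension at least $8$. This model is of no use in codimension $4$, since the space of metrics of positive scalar curvature on $S^3$ is contractible \cite{BK}. Our metrics instead vary along the singular set, on a scale which is comparable to the distance from it. The construction works for all products.

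\begin{mthm}\label{thm:B}
Let $S$ be a closed manifold and let $F$ be a closed, simply connected spin manifold of dimension $q\geq3$, with $\dim S+q\geq5$. Then $S\times F$ carries an $L^\infty$-metric of positive scalar curvature away from $S\times\{\mathrm{pt}\}$.
\end{mthm}

No assumption is made on $S$. Once a singular metric has been constructed on a tube, the complement of the tube can be exchanged by surgery. This gives a criterion in terms of bordism.

\begin{mthm}\label{thm:C}
Let $M$ be a closed, connected spin manifold of dimension $n\geq5$, and let $u\colon M\to B\pi$ classify its universal cover. Let $S_1,\dots,S_k\subset M$ be disjoint closed submanifolds of codimensions $q_i\geq4$, with trivialized normal bundles and the induced spin structures. Suppose that for some closed spin manifolds $F_i$ of dimension $q_i$ the class
\[
[M,u]-\sum_{i=1}^k\,[S_i\times F_i,\,u\circ\pr_1]\in\Om_n(B\pi)
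\]
is represented by a manifold of positive scalar curvature, possibly empty. Then $M$ carries an $L^\infty$-metric of positive scalar curvature away from $S_1\cup\dots\cup S_k$.
\end{mthm}

For fundamental groups of small geometric dimension the criterion is always met, whatever the index of the Dirac operator may be.

\begin{mcor}\label{cor:D}
Let $M$ be a closed, connected spin manifold of dimension $n\geq5$ with fundamental group $\pi$. Then $M$ carries an $L^\infty$-metric of positive scalar curvature away from
\begin{enumerate}
\item a point and finitely many disjoint circles, if $\pi$ is free;
\item a submanifold of codimension $4$, if $n\in\{5,6\}$ and $B\pi$ has a CW model of dimension at most $n-3$.
\end{enumerate}
\end{mcor}

The singularities cannot be smoothed, even if the underlying manifold has smooth metrics of positive scalar curvature. For point singularities in certain dimensions $n\geq8$ a statement of this type is proved in \cite{CFZ}.

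\begin{mcor}\label{cor:E}
For every $n\geq5$ there is an $L^\infty$-metric on $S^n$, of positive scalar curvature away from a torus $T$ of codimension $4$, which is not a limit in $C^2_{\mathrm{loc}}(S^n\setminus T)$ of smooth metrics on $S^n$ with non-negative scalar curvature.
\end{mcor}

We do not decide the conjecture in dimension $4$, nor its special case of isolated singularities in dimensions $5$, $6$ and $7$.

The method resembles the parametrized Gromov--Lawson construction of J.-B.~Korda\ss\ \cite{Ko}, which builds on work of V.~Chernysh \cite{Ch} and M.~Walsh \cite{Wal}. There the construction is carried out for a whole compact family at once. It produces a standard tube with small fibres around a submanifold, and the piece on one side of the sphere bundle can then be exchanged for another one. We start from a standard conical tube around $S$ and exchange pieces of its sphere bundle over small balls of the base $S\times(0,3)$. Each exchange creates or moves a \emph{wall}, that is, a hypersurface of the base over which a copy of $F$ is inserted. Infinitely many exchanges leave a single wall $S\times\{r=\frac32\}$, which gives $S\times F$. After rescaling, these exchanges belong to compact families, and this keeps the metric bounded. We need no continuity in the family parameter, so we prove the required statement directly instead of quoting the theorem of \cite{Ko}.

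The idea of removing an index obstruction by infinitely many surgeries of bounded complexity is due to J.~Block and S.~Weinberger \cite{BW}, who used it on non-amenable open manifolds. The idea of absorbing such an obstruction in an $L^\infty$-singularity is that of \cite{CFZ}.

\section{Preliminaries}

\subsection{Surgery relative to the boundary}

By the theorem of Gromov--Lawson \cite{GLb} and Schoen--Yau \cite{SY}, positive scalar curvature is preserved by surgeries of codimension at least $3$. The metric is changed only in an arbitrarily small neighbourhood of the surgery sphere. We use the following standard consequence (cf.\ \cite{RS}), and recall its proof because we impose no product structure at the boundary.

\begin{prop}\label{prop:ext}
Let $V$ and $V'$ be compact spin manifolds of dimension $n\geq5$ whose boundaries are identified, together with collars and spin structures. Suppose that they are equipped with maps to an aspherical CW complex $K$ which agree on the boundary, and that
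\begin{enumerate}
\item $V\cup_\partial(-V')$ represents $0\in\Om_n(K)$;
\item $V$ is connected and $\pi_1(V)\to\pi_1(K)$ is an isomorphism.
\end{enumerate}
Then for every metric $g'$ of positive scalar curvature on $V'$ there is a metric of positive scalar curvature on $V$ which agrees with $g'$ near the boundary.
\end{prop}

\begin{proof}
Regard a null-bordism $W$ as a bordism from $V$ to $V'$ which is a product along the boundary. By spin surgeries in the interior we can make $W$ connected and $\pi_1(W)\to\pi_1(K)$ bijective. Then $\pi_2(W,V)$ is a finitely generated $\Z[\pi_1(K)]$-module. Its generators are represented by embedded $2$-spheres in $W$, whose normal bundles are trivial because $W$ is spin. Surgery on these makes $(W,V)$ $2$-connected.

As $\dim W\geq6$, Wall's theorem on geometrical connectivity \cite{Wa} gives a handle decomposition of $W$ relative to $V$ with handles of index at least $3$. Reading it backwards, we obtain $V$ from $V'$ by adding spheres and by performing surgeries of codimension at least $3$ in the interior.
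\end{proof}

\subsection{Walls}

Fix $S$ and $F$ as in Theorem~\ref{thm:B}, and put $s=\dim S$ and $n=s+q$. Choose disjoint closed discs $D_\pm\subset F$ with centres $y_\pm$ and polar coordinates $(\varrho,\omega)\in(0,1]\times S^{q-1}$. Put
\[
C=F\setminus\Int(D_+\cup D_-),\qquad F^\circ=F\setminus\{y_+,y_-\}.
\]
Since $q\geq3$, both $C$ and $S^{q-1}$ are simply connected.

Let $\chi\colon(0,1]\to[0,\infty)$ be smooth with $\chi'<0$ on $(0,1)$, tending to $\infty$ at $0$ and vanishing to infinite order at $1$. Define a smooth proper function $\varphi\colon F^\circ\to\R$ by
\[
\varphi=0\ \text{ on } C,\qquad \varphi=\pm\chi(\varrho)\ \text{ on } D_\pm\setminus\{y_\pm\}.
\]
Its only critical value is $0$. For $t\neq0$ we write $\psi(t,\omega)$ for the point of the sphere $\varphi^{-1}(t)$ with angular coordinate $\omega$.

\begin{dfn}\label{dfn:state}
Let $X$ be a manifold of dimension $s+1$. A smooth function $f\colon X\to\R$ is called \emph{regular} if $f$ and $df$ have no common zero. In this case we put
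\[
V_f=\{(x,y)\in X\times F^\circ\mid\varphi(y)=f(x)\}
\]
and call $f^{-1}(0)$ the \emph{wall} of $f$. A \emph{state} on $X$ is a pair $(f,G)$, consisting of a regular function $f$ and a riemannian metric $G$ on $X\times F$, such that the induced metric on $V_f$ has positive scalar curvature.
\end{dfn}

At a point of $V_f$ we have $d\varphi\neq0$ or $df\neq0$. Hence $V_f$ is a smooth cooriented hypersurface of dimension $n$. The projection $V_f\to X$ is proper. Its fibre is $C$ over the wall and $S^{q-1}$ elsewhere. For $U\subset X$ we denote the preimage of $U$ by $V_f|_U$.

We write $B(\rho)$ for the closed ball of radius $\rho$ in $\R^{s+1}$ and put $B=B(1)$. Let $\mathcal Z$ be the space of states on $B$, with the $C^\infty$-topology. Since $V_f$ is compact for $f\in C^\infty(B)$, the space $\mathcal Z$ is \emph{open} in the space of all pairs consisting of a function on $B$ and a symmetric $2$-tensor on $B\times F$.

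\subsection{The conical tube}\label{sec:tube}

Choose a smooth concave function $a\colon[0,r_1]\to[0,\infty)$ with the following properties: $a(r)=r/2$ for $r\le3$, $|a'|<1$ on $[0,r_1)$, and $a(r)=c\sin((r_1-r)/c)$ near $r_1$ for some $c>0$. Then $dr^2+a^2g_{S^{q-1}}$ is a smooth metric on $S^q$ minus a point, with a conical end at $r=0$ and a round cap at $r=r_1$. Its scalar curvature
\[
(q-1)(q-2)\frac{1-a'^2}{a^2}-2(q-1)\frac{a''}{a}
\]
is bounded below by a constant $\kappa_0>0$, and it equals $3(q-1)(q-2)r^{-2}$ for $r\le3$. Choose a metric $g_S$ on $S$, scaled so that $|\scal_{g_S}|\le\kappa_0/2$. Then
\begin{equation}\label{eq:model}
g_S+dr^2+a(r)^2g_{S^{q-1}}
\end{equation}
has positive scalar curvature, which is at least $r^{-2}$ for $r\le3$.

Now let $X=S\times(0,3)$, with $r$ the second coordinate. Choose a metric $\gamma$ on $F$ which induces $\frac14g_{S^{q-1}}$ on $\varphi^{-1}(1)$, and put
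\[
\hat b=r^{-2}(g_S+dr^2),\qquad \hat G=\hat b+\gamma,\qquad G_0=r^2\hat G .
\]
For the constant function $1$, the manifold $V_1$ with the metric induced by $G_0$ is the part $\{r<3\}$ of \eqref{eq:model}. So $(1,G_0)$ is a state on $X$.

The metric $\hat b$ is asymptotically hyperbolic as $r\to0$. In particular, all covariant derivatives of its curvature are bounded, and its injectivity radius is bounded below on $\{r\le2\}$.

\begin{dfn}\label{dfn:uniform}
A state $(f,G)$ on $X=S\times(0,3)$ is called \emph{uniform} if
\begin{enumerate}
\item the function $f$, the metric $r^{-2}G$ and its inverse are bounded with respect to $\hat G$, together with each of their covariant derivatives;
\item there is $\kappa>0$ such that $|f|+|df|_{\hat b}\geq\kappa$ on $X$ and $\scal\geq\kappa r^{-2}$ on $V_f$.
\end{enumerate}
\end{dfn}

The state $(1,G_0)$ is uniform.

\section{Main Results}

\subsection{Main technical result}

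The following is a quantitative version of Theorem~\ref{thm:B}.

\begin{thm}\label{thm:main}
Let $S$ and $F$ be as in Theorem~\ref{thm:B}. There are a smooth metric $g$ of positive scalar curvature on $S\times(F\setminus\{y_-\})$ and a coordinate disc $D^q\subset F$ centred at $y_-$ with the following property. Let $r$ be the radial coordinate on $D^q$, let $e=g_S+g_{\mathrm{eucl}}$, and let $\nabla$ be the connection of $e$. Then
\[
\Lambda^{-1}e\le g\le\Lambda e,\qquad \scal_g\geq\kappa r^{-2},\qquad |\nabla^jg|_e\le C_jr^{-j}\quad(j\geq1)
\]
on $S\times(D^q\setminus\{0\})$, for suitable positive constants $\Lambda$, $\kappa$ and $C_j$.
\end{thm}

We deduce this from two propositions. The first says that walls can be changed at will over a compact set.

\begin{prop}\label{prop:compact}
Let $(f,G)$ be a state on $X=S\times(0,3)$, and let $f'$ be a regular function which agrees with $f$ outside a compact set. Then $V_{f'}$ has a metric of positive scalar curvature which agrees with the metric induced by $G$ outside a compact set.
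\end{prop}

It is proved in \S\ref{sec:local}. The second says that the sign of $f$ can be reversed on the whole end $r\to0$ without loss of uniformity.

\begin{prop}\label{prop:end}
There is a uniform state $(f,G)$ on $X=S\times(0,3)$ such that $f\le-1$ for $r\le1$, and $(f,G)=(1,G_0)$ for $r\geq2$.
\end{prop}

It is proved in \S\ref{sec:families}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(f,G)$ be given by Proposition~\ref{prop:end}. Choose a smooth function $f'$ which agrees with $f$ for $r\le1$ and for $r\geq2$, has the same sign as $r-\frac32$ everywhere, and equals $r-\frac32$ near the slab $\{|r-\frac32|\le\delta\}$ for some $\delta>0$. This function is regular. By Proposition~\ref{prop:compact}, $V_{f'}$ has a metric $g$ of positive scalar curvature which is induced by $G$ for $r$ close to $0$ and for $r$ close to $3$.

We identify the manifold $V_{f'}$. Over the slab, the projection $(p,r,y)\mapsto(p,y)$ is a diffeomorphism onto $S\times\varphi^{-1}[-\delta,\delta]$. Over $\{r\neq\frac32\}$ we have the parametrization
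\[
\iota(p,r,\omega)=\big(p,\,r,\,\psi(f'(p,r),\omega)\big),\qquad p\in S,\ \omega\in S^{q-1}.
\]
Near the boundary of the slab, these two descriptions differ only by a change of the radial coordinate in $D_\pm$.

Near $r=3$ the metric $g$ equals \eqref{eq:model}, so we can attach the part $\{r\geq3\}$ of \eqref{eq:model}. This fills in $S\times\{y_+\}$. The result is a smooth metric of positive scalar curvature on $S\times(F\setminus\{y_-\})$, and $(r,\omega)$ are polar coordinates on a disc centred at $y_-$. We take a smaller concentric disc as $D^q$, so that $r\le1$ on it and $g$ is induced by $G$ there.

For $r\le1$ the function $f'=f$ takes its values in a compact subset of $(-\infty,0)$, and all its derivatives are bounded with respect to $\hat b$. Therefore $\iota$ is a map with bounded derivatives from $\hat b+g_{S^{q-1}}$ to $\hat G$, and $\iota^*\hat G$ is uniformly equivalent to $\hat b+g_{S^{q-1}}$. By Definition~\ref{dfn:uniform}, the metric $r^{-2}g$ is then uniformly equivalent to $\hat b+g_{S^{q-1}}$ and has bounded derivatives with respect to it. Since
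\[
r^2(\hat b+g_{S^{q-1}})=g_S+dr^2+r^2g_{S^{q-1}}=e,
\]
the first and the third estimate follow. The second is part of Definition~\ref{dfn:uniform}.
\end{proof}

\begin{rem}
The metric $g$ is more regular than the conjecture requires. The boundary terms which arise in integrating by parts once or twice over $\{r\geq\rho\}$ are $O(\rho^{q-2})$. Hence $g\in W^{1,p}$ for $1\le p<q$, and $g\in W^{2,p}$ for $1\le p<q/2$. In particular, its distributional scalar curvature has no singular part along $S$. It is an integrable function with a positive lower bound.
\end{rem}

\subsection{Applications}

Theorem~\ref{thm:B} is contained in Theorem~\ref{thm:main}. We derive the other statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A $\Kt$ surface is simply connected and spin, so Theorem~\ref{thm:B} provides the metric. As $\hat A(\Kt)=2$, the projection $T^{n-4}\times\Kt\to T^{n-4}$ has non-zero $\hat A$-degree. A closed spin manifold with a map of non-zero $\hat A$-degree to a torus has no smooth metric of positive scalar curvature \cite{GLa}, \cite[Chapter IV]{LM}. Our metric is not Ricci-flat, so it contradicts the conjecture.
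\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $q_i\geq4$, we can replace $F_i$ by a non-empty, connected, simply connected manifold in its spin bordism class. Equip $P_i=S_i\times F_i$ with the singular metric of Theorem~\ref{thm:B}. Use the trivialization of the normal bundle to identify a closed tube $T_i=S_i\times D^{q_i}$ around $S_i$ in $M$ with a tube around the singular set in $P_i$. We take this identification to preserve the spin structures and to extend to slightly larger tubes. After a homotopy, $u|_{T_i}$ factors through $S_i$.

Let $N$ be a manifold of positive scalar curvature which represents the class in the statement, and put
\[
V=M\setminus\bigcup_i\Int T_i,\qquad V'=N\sqcup\bigsqcup_i\,(P_i\setminus\Int T_i).
\]
The manifold $V'$ carries a smooth metric of positive scalar curvature. Cutting and pasting along $\bigcup_i\partial T_i$ shows that
\[
[V\cup_\partial(-V')]=[M]-[N]-\sum_i[P_i]=0\in\Om_n(B\pi).
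\]
By general position, $V$ is connected and has fundamental group $\pi$. Proposition~\ref{prop:ext} gives a metric of positive scalar curvature on $V$ which agrees with the metric of $P_i$ near $\partial T_i$. We extend it over each $T_i$ by the singular metric of $P_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
(i) Represent a free basis of $\pi$ by disjoint embedded circles $S_1,\dots,S_k$, and let $S_0$ be a point not on them. The normal bundles are trivial because $M$ is orientable. Since $B\pi$ is a wedge of $k$ circles, we have $\Om_n(B\pi)\cong\Om_n\oplus(\Om_{n-1})^k$. So every class has the form $\sum_{i=0}^k[S_i\times F_i]$, whichever spin structures the circles carry. Now apply Theorem~\ref{thm:C}.

(ii) The groups $\Om_3$, $\Om_5$ and $\Om_6$ vanish, and $\Om_4\cong\Z$ is generated by $\Kt$. Thus $H_{n-4}(\pi;\Om_4)$ is the only term of total degree $n$ in the Atiyah--Hirzebruch spectral sequence which can be non-zero. It follows that there is $z\in H_{n-4}(\pi;\Z)$ such that $[M,u]=[S\times\Kt]$ for every closed spin manifold $S\to B\pi$ representing $z$.

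Since $n-4\le2$, the class $z$ lifts to $H_{n-4}(M;\Z)$. By general position the lift is represented by a closed oriented submanifold $S\subset M$. Its normal bundle is a spin bundle of rank $4$ over a manifold of dimension at most $2$, and is therefore trivial. Again Theorem~\ref{thm:C} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Embed $T=T^{n-4}$ as a hypersurface in $\R^{n-3}\subset S^n$. It bounds a compact domain of $\R^{n-3}$, so the obvious normal framing induces a bounding spin structure. Hence $[S^n]=0=[T\times\Kt]$. The proof of Theorem~\ref{thm:C} yields a singular metric $g$ on $S^n$ which agrees, on a tube around $T$, with the singular metric on $T\times\Kt$.

Suppose that smooth metrics $g_j$ with $\scal_{g_j}\geq0$ converge to $g$ in $C^2_{\mathrm{loc}}(S^n\setminus T)$. Use a fixed cutoff function to interpolate between $g_j$ and $g$ on a compact shell inside the tube. For large $j$ the interpolated metric has positive scalar curvature on the shell. Inserting it into $T\times\Kt$, we obtain a smooth metric whose scalar curvature is non-negative and not identically zero. Its conformal Laplacian has positive first eigenvalue, so it is conformal to a metric of positive scalar curvature. We saw in the proof of Theorem~\ref{thm:A} that there is no such metric.
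\end{proof}

\section{Proof of Proposition~\ref{prop:compact}}\label{sec:local}

We first change a wall inside a single ball. This is the only place where surgery enters the proof of Theorem~\ref{thm:main}, and where the spin structure on $F$ and the assumption $n\geq5$ are used.

\begin{lem}\label{lem:local}
Let $(f,G)\in\mathcal Z$, and let $f'$ be a regular function on $B$ which agrees with $f$ outside $B(\frac12)$. Then there is a metric $G'$ such that $(f',G')\in\mathcal Z$ and $G'=G$ outside $B(\frac34)\times F$.
\end{lem}

\begin{proof}
By Sard's theorem there is $\rho\in(\frac12,\frac34)$ such that $\partial B(\rho)$ is transverse to the wall of $f$. Put $A=B(\rho)$. Then $V_f|_A$ and $V_{f'}|_A$ are compact $n$-manifolds which coincide near their common boundary. As cooriented hypersurfaces in $A\times F$ they inherit spin structures. We verify the hypotheses of Proposition~\ref{prop:ext} for $V=V_{f'}|_A$ and $V'=V_f|_A$, with $K$ a point.

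Choose a smooth function $h$ on $A\times[0,1]$ which equals $f$ near $A\times\{0\}$ and near $\partial A\times[0,1]$, and equals $f'$ near $A\times\{1\}$. After a perturbation supported in the interior, $0$ is a regular value of $h$. Then
\[
\{(x,t,y)\in A\times[0,1]\times F^\circ\mid\varphi(y)=h(x,t)\}
\]
is a compact cooriented hypersurface in a spin manifold. It is a spin bordism between $V_f|_A$ and $V_{f'}|_A$ which is a product along the boundary. This gives hypothesis (i).

Put $A_\pm=\{x\in A\mid\pm f'(x)\geq0\}$ and $Y=A_+\cap A_-$. As a topological space,
\[
V_{f'}|_A=(A_-\times S^{q-1})\ \cup_{Y\times\partial D_-}\ (Y\times C)\ \cup_{Y\times\partial D_+}\ (A_+\times S^{q-1}).
\]
The factors $S^{q-1}$ and $C$ are connected and simply connected. By van Kampen's theorem for groupoids, the projection to $A_-\cup_YA_+=A$ therefore induces an equivalence of fundamental groupoids. So $V_{f'}|_A$ is connected and simply connected, which is hypothesis (ii).

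We obtain a metric of positive scalar curvature on $V_{f'}|_A$ which is induced by $G$ near the boundary. Using a partition of unity, extend it to a metric $G'$ on $B\times F$ which agrees with $G$ outside $A\times F$. Over $B\setminus A$ nothing has changed, so $(f',G')$ is a state.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Let $L=\supp(f'-f)$. Choose smooth functions $\lambda_1,\dots,\lambda_k$ whose sum is $1$ on $L$, such that each $\lambda_j$ is supported in the image of $B(\frac12)$ under some smooth embedding $B\to X$. Put
\[
f_j=f+(\lambda_1+\dots+\lambda_j)(f'-f),\qquad 0\le j\le k,
\]
so that $f_0=f$ and $f_k=f'$. These functions need not be regular, and we perturb them.

Let $\zeta$ be a compactly supported function which equals $1$ on an open neighbourhood $U$ of $L$. For all sufficiently small $\eta>0$, the pair $(f+\eta\zeta,G)$ is a state and the functions $f'+t\zeta$, $0\le t\le\eta$, are regular. By Sard's theorem we can choose such an $\eta$ for which $-\eta$ is a regular value of every $f_j$. Then each $f_j+\eta\zeta$ is regular. Indeed, it equals $f_j+\eta$ on $U$ and $f+\eta\zeta$ outside $L$.

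Applying Lemma~\ref{lem:local} $k$ times, we obtain a state $(f'+\eta\zeta,G')$ with $G'=G$ outside a compact set. Finally, the hypersurfaces $V_{f'+t\zeta}$, $0\le t\le\eta$, form a compactly supported isotopy. We use it to carry the metric over to $V_{f'}$.
\end{proof}

\section{Proof of Proposition~\ref{prop:end}}\label{sec:families}

Lemma~\ref{lem:local} gives no estimate for $G'$, and we have to apply it infinitely often. We first show that a compact family of states needs only finitely many different modifications. Then we arrange all modifications in finitely many rounds.

\subsection{Compact families of states}

Fix a smooth function $\beta\colon B\to[0,1]$ which equals $1$ on $B(\frac14)$ and is supported in $B(\frac12)$.

\begin{lem}\label{lem:family}
For every compact set $\mathcal K\subset\mathcal Z$ there is a compact set $\mathcal K'\subset\mathcal Z$ with the following property. For each $(f,G)\in\mathcal K$ there are a number $t\geq2$ and a metric $G'$ such that
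\[
(f-t\beta,\,G')\in\mathcal K'\qquad\text{and}\qquad G'=G\ \text{ outside } B(\tfrac34)\times F.
\]
\end{lem}

\begin{proof}
Let $\tau=(f,G)\in\mathcal K$. By Sard's theorem, the function $f/\beta$ on $\{\beta>0\}$ has a regular value $t_\tau\geq2$. We claim that $f-t_\tau\beta$ is regular. At a zero with $\beta>0$ its differential is $\beta\,d(f/\beta)\neq0$. At a zero with $\beta=0$ we have $f=0$ and $d\beta=0$, so its differential is $df\neq0$.

By Lemma~\ref{lem:local} there is a symmetric tensor $H_\tau$, supported in $B(\frac34)\times F$, such that $(f-t_\tau\beta,G+H_\tau)\in\mathcal Z$. The translation
\[
\Theta_\tau(\tilde f,\tilde G)=(\tilde f-t_\tau\beta,\ \tilde G+H_\tau)
\]
is continuous and $\mathcal Z$ is open. Hence $\tau$ has a closed neighbourhood $\mathcal U_\tau$ in $\mathcal K$ with $\Theta_\tau(\mathcal U_\tau)\subset\mathcal Z$. Finitely many of these neighbourhoods cover $\mathcal K$. Let $\mathcal K'$ be the union of the corresponding compact sets $\Theta_\tau(\mathcal U_\tau)$.
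\end{proof}

\subsection{All scales at once}

Recall from \S\ref{sec:tube} that $\hat b$ has bounded geometry. Choose $\varepsilon>0$ so small that, for every $x\in S\times(0,1]$, the closed $\hat b$-ball of radius $2\varepsilon$ around $x$ lies in $\{r<2\}$ and $2\varepsilon$ is less than half the injectivity radius at $x$. After choosing an orthonormal basis at $x$, we obtain a chart
\[
\Phi_x\colon B(2)\to X,\qquad \Phi_x(w)=\exp^{\hat b}_x(\varepsilon w).
\]
In these charts the coefficients of $\hat b$ and of its inverse, and the functions $(r/r(x))^{\pm1}$, are bounded in every $C^j$-norm, independently of $x$.

Let $\mathcal N$ be a maximal $\frac\varepsilon4$-separated subset of $S\times(0,1]$. It is locally finite in $X$, and the sets $\Phi_x(B(\frac14))$, $x\in\mathcal N$, cover $S\times(0,1]$. By volume comparison, the number of points of $\mathcal N$ within distance $2\varepsilon$ of a given one is uniformly bounded. Hence there is a finite partition
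\[
\mathcal N=\mathcal N_1\sqcup\dots\sqcup\mathcal N_m
\]
such that, for each $i$, the balls $\Phi_x(B)$ with $x\in\mathcal N_i$ are pairwise disjoint.

\begin{proof}[Proof of Proposition~\ref{prop:end}]
Starting with $(f_0,G_0)=(1,G_0)$, we construct uniform states $(f_i,G_i)$ for $i=1,\dots,m$ such that
\begin{enumerate}
\item $f_i\le f_{i-1}$ everywhere;
\item $f_i\le f_{i-1}-2$ on $\Phi_x(B(\frac14))$ for every $x\in\mathcal N_i$;
\item $(f_i,G_i)=(f_{i-1},G_{i-1})$ for $r\geq2$.
\end{enumerate}
Suppose that $(f_{i-1},G_{i-1})$ has been constructed. For $x\in\mathcal N_i$ consider the rescaled state
\[
\tau_x=\big(f_{i-1}\circ\Phi_x,\ r(x)^{-2}(\Phi_x\times\mathrm{id}_F)^*G_{i-1}\big).
\]
It is defined on $B(2)$. By uniformity, these functions, these metrics and their inverses are bounded in every $C^j$-norm, independently of $x$. Moreover, $|f|+|df|$ and the scalar curvature of $V_f$ have positive lower bounds which are independent of $x$, where $f$ denotes the first component of $\tau_x$.

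By the Arzel\`a--Ascoli theorem, every sequence of these states has a subsequence which converges smoothly on the interior of $B(2)$. The two lower bounds pass to the limit, so the limit is again a state. Thus the restrictions of the $\tau_x$ to $B$ lie in a compact set $\mathcal K\subset\mathcal Z$.

Let $\mathcal K'$ be given by Lemma~\ref{lem:family}. For each $x\in\mathcal N_i$ replace $\tau_x|_B$ by the element of $\mathcal K'$ which that lemma provides, multiply its metric by $r(x)^2$, and transfer it back to $\Phi_x(B)$. The modifications are supported in the interiors of the balls $\Phi_x(B)$, which are disjoint and form a locally finite family. Together they define a smooth state $(f_i,G_i)$ on $X$, and it satisfies (i)--(iii).

This state is uniform. Outside the balls it agrees with $(f_{i-1},G_{i-1})$. On the balls, the bounds of Definition~\ref{dfn:uniform} follow from the compactness of $\mathcal K'\subset\mathcal Z$ and from the uniform control of the charts $\Phi_x$.

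Every point of $S\times(0,1]$ lies in some $\Phi_x(B(\frac14))$. So (i) and (ii) give $f_m\le-1$ for $r\le1$, and (iii) gives $(f_m,G_m)=(1,G_0)$ for $r\geq2$. Hence $(f_m,G_m)$ is the required state.
\end{proof}

\end{document}
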